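\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[numbers]{natbib}
\newtheorem{assumption}{Assumption}
\newtheorem{result}{Result}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}

\title{\bf Proximal Learning of Latent Class Models\\ with Unseparated Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A latent class model describes $n$ discrete items as a mixture of $k$ product distributions. How quickly such a distribution can be learned, when the classes need not be separated or even identified, is a long-standing question. For binary items and total variation error $\eps$, the best bounds known to us are a running time of $(n/\eps)^{O(k^2)}$ and a statistical query lower bound of $n^{\Omega(\sqrt{k})}$. We show that the exponent can be made linear in $k$: items with $b$ levels can be learned in time $(nb/\eps)^{O(k)}$, with no condition on the classes. The method resembles an idea developed for reconciling randomized trials. Strata that differ only in the distribution of a latent variable are compared through regressions of proxies, and are pooled when an equivalence test certifies that they agree. The method also applies when mixture weights may be negative, and for that class we prove that a linear exponent is optimal among statistical query algorithms. For nonnegative weights, we raise the lower bound to $n^{\Omega(k^{2/3})}$ by hiding a noisy parity of $\ell$ items in $O(\ell^{3/2})$ classes. The exact exponent for nonnegative weights, now between $k^{2/3}$ and $k$, remains open.
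\end{abstract}

\section{Introduction}

Associations among diagnostic tests, questionnaire items or genetic markers are often attributed to an unmeasured class, within which the measurements are independent \citep{goodman}. With $k$ classes and $n$ binary items, this model has fewer than $k(n+1)$ parameters, so a moderate sample determines the joint distribution accurately. Computing an accurate estimate is much harder. The likelihood is not concave, and classes may be rare, nearly identical, or distinguishable only through high-order interactions. The problem of learning such mixtures goes back to \citet{kearns94}.

Two goals should be distinguished. \textit{Parameter recovery} asks for the classes themselves, and requires rank or separation conditions \citep{allman,jain,gordon24}. \textit{Density estimation} asks for a distribution within total variation distance $\eps$ of the truth. It is well posed for every latent class model, and it is our goal here.

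Polynomial-time algorithms were first found for two classes \citep{freund,cryan}. \citet{fos} treated every fixed $k$, with running time $(n/\eps)^{O(k^3)}$ for binary items. \citet{cm} reduced this to $(n/\eps)^{O(k^2)}$ times a function of $k$, and proved a lower bound of $n^{\Omega(\sqrt k)}$ for statistical query algorithms. To our knowledge, neither exponent has since been improved.

The existing approaches face three difficulties. First, the general algorithms search over a grid of class parameters. A $k\times k$ block of parameters at resolution $1/n$ already has $n^{k^2}$ values. Second, spectral methods avoid this search, but their cost depends on a singular value or separation parameter that can be zero. Third, the lower bound uses of order $\ell^2$ classes to conceal an interaction among $\ell$ items, and it has been unclear whether so many are needed.

In this paper, we learn the distribution without estimating any class. We borrow the language of proxies and equivalence tests from \citet{xu}, who ask whether two trials agree after accounting for an unmeasured effect modifier. Building on proximal causal inference \citep{miao,liu}, they use a proxy whose relation to the latent variable is the same in both trials. The outcome mean and the proxy mean are linear in the same latent quantity, so a regression of the proxy can replace that quantity in comparisons between populations. They then use equivalence tests to certify agreement up to a margin.

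In a latent class model, the strata defined by earlier items play the role of the trials, since they affect later items only through their class composition. We read the items in order and pool strata whose proxy regressions are equivalent. Two new ingredients make this efficient. The relevance of the proxies, which \citet{xu} assume, holds automatically with an explicit constant. In addition, a suitable equivalence test leaves only $O(n/\eps)^k$ strata after pooling. The resulting running time is $(nb/\eps)^{O(k)}$ for items with $b$ levels. We complement it with statistical query lower bounds of $n^{\Omega(k^{2/3})}$ for latent class models and $n^{\Omega(k)}$ for mixtures with signed weights.

Several other ideas that we use have precedents. Merging states with similar futures is a standard way to learn probabilistic automata, usually under a distinguishability condition \citep{ron,clark}. Two-stage regression has been used to learn predictive states \citep{hefny}. Expressing one conditional distribution through others is central to \citet{kakade} and \citet{liumoitra}, whose learners can sample conditionally on histories of their choice. We use only independent observations.

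Section \ref{s:setup} introduces the model. Section \ref{s:learn} develops the equivalence test and the learning procedure, and Section \ref{s:lower} gives the lower bounds. Section \ref{s:app} treats continuous items, and Section \ref{s:disc} discusses what remains open. All proofs are in Appendix \ref{app:proofs}.

\section{Notation and setup}
\label{s:setup}

Let $Y=(Y_1,\dots,Y_n)$ be a vector of items, each with $b\ge2$ levels, and let $D$ denote its distribution. We observe independent copies of $Y$. For a signed measure $\nu$ on a finite set, write $\|\nu\|_1=\sum_y|\nu(y)|$. The total variation distance between two distributions is half the $\|\cdot\|_1$ norm of their difference.

A \textit{$k$-term signed mixture} is a measure
\[
\nu=\sum_{u=1}^k w_uP_u,\qquad P_u=P_{u1}\otimes\cdots\otimes P_{un},
\]
where each $P_{uj}$ is a probability distribution on the $b$ levels and the weights $w_u$ are arbitrary real numbers. We write $P_{u,<j}$ and $P_{u,>j}$ for the products over the items before and after $j$.

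\begin{assumption}\label{a:mix} (Mixture structure). The probability distribution $D$ is a $k$-term signed mixture, for a known $k$.
\end{assumption}

A \textit{latent class model} is the special case with nonnegative weights. There $w_u$ is the probability that an unmeasured class $U$ equals $u$, and the items are independent given $U$. Assumption \ref{a:mix} permits zero weights, so $k$ need only be an upper bound. It places no other restriction on the weights or the components.

For a given collection of items, a \textit{proxy} is an indicator $1\{Y_J=z\}$, where $J$ is a set of at most $k-1$ of those items and $z$ is a list of levels. The empty set gives the constant proxy $1$. Let $W$ be the vector of all proxies, and let $\mu(\nu)=\int W\,d\nu$. Throughout,
\[
\Lambda=(3nb)^{k-1}.
\]
The length of $W$ is at most $(1+nb)^{k-1}\le\Lambda$.

\section{Proximal equivalence testing and learning}
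\label{s:learn}

Let $C$ be any function of $Y_1,\dots,Y_t$, and call the event $\{C=a\}$ a stratum. If it has positive probability, the conditional distribution of the remaining items is
\begin{equation}\label{eq:stratum}
\nu_a=\sum_{u=1}^k\frac{w_uP_u(C=a)}{D(C=a)}\,P_{u,>t}.
\end{equation}
All strata therefore share the same $k$ components. This invariance allows us to compare them using proxies formed from the remaining items.

\subsection{Equivalence testing for strata}

We first show that the proxies detect every difference between strata.

\begin{result}\label{r:relevance} (Proxy relevance). Every $k$-term signed mixture $\nu$ on at most $n$ items satisfies
\[
\|\nu\|_1\le\Lambda\,\|\mu(\nu)\|_\infty .
\]
\end{result}

That interactions of order less than $k$ suffice is known, as is the device of using one item to eliminate one component \citep{cm,gordon22}. What we need is that the inequality is linear, with a constant that does not depend on the components.

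By duality, Result \ref{r:relevance} says that for any outcome $f(Y)$ with $|f|\le1$, there is a vector $c$ with $\|c\|_1\le\Lambda$ such that $\E[f(Y)\mid U]=c^\top\E[W\mid U]$. The outcome mean in any stratum is thus a fixed linear function of the proxy means in that stratum. This parallels the substitution made by \citet{xu}, but is valid for all outcomes and without a relevance assumption.

One could pool two strata whenever their proxy means differ by at most $\delta/\Lambda$. However, a $k$-dimensional set can need $(\Lambda/\delta)^{\Omega(k)}$ cells at that resolution, which would bring back the exponent $k^2$. We therefore add a second stage. Given estimates $\wh\mu_a$ of $\mu(\nu_a)$ for a finite collection $\mathcal A$ of strata, define
\begin{equation}\label{eq:norm}
\|x\|_*=\min_{c\in\R^{\mathcal A}}\Big\{\|c\|_1+\Lambda\Big\|x-\sum_{a\in\mathcal A}c_a\wh\mu_a\Big\|_\infty\Big\}.
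\end{equation}
This is a penalized regression of $x$ on the first-stage estimates, and it can be computed by linear programming. Only the residual is charged the factor $\Lambda$. The fitted part is charged $\|c\|_1$, because each regressor comes from a probability distribution. We declare two strata \textit{equivalent} if $\|\wh\mu_a-\wh\mu_{a'}\|_*\le\delta$.

\begin{result}\label{r:equiv} (Equivalence test). Let $\nu_a$, $a\in\mathcal A$, be probability distributions in the linear span of the same $k$ product distributions on at most $n$ items. Let $0<\delta\le1$, and suppose that $\|\wh\mu_a-\mu(\nu_a)\|_\infty\le\delta/(4\Lambda)$ for every $a$. Then:
\begin{enumerate}[(i)]
\item If $a$ and $a'$ are declared equivalent, then $\|\nu_a-\nu_{a'}\|_1\le2\delta$.
\item A subset of $\mathcal A$ containing no two distinct equivalent members has at most $(6/\delta)^k$ elements.
\end{enumerate}
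\end{result}

Part (i) makes the test a certificate of agreement on all remaining items jointly. Part (ii) shows that the test pools many strata. The factor $\Lambda$ affects the precision required of the first stage, but it does not affect the number of groups.

\subsection{Learning by sequential pooling}

Fix a target error $\eps\in(0,1)$, and set
\[
\delta=\frac{\eps}{5n},\qquad B=\lfloor(6/\delta)^k\rfloor+1,\qquad
\gamma=\frac{\delta}{bB},\qquad \tau=\frac{\gamma\delta}{8\Lambda}.
\]
We construct summaries $S_t=g_t(S_{t-1},Y_t)$, each with at most $B$ values, starting from a constant $S_0$. For $t=1,\dots,n$, proceed as follows.
\begin{enumerate}
\item Put $C_t=(S_{t-1},Y_t)$. Using a fresh batch of observations, compute the empirical frequency of $\{C_t=a,\,Y_J=z\}$ for every value $a$ and every proxy $1\{Y_J=z\}$ formed from $Y_{t+1},\dots,Y_n$. Write $\wh p_a$ for the frequency of $\{C_t=a\}$.
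\item Call $a$ \textit{common} if $\wh p_a\ge\gamma$, and \textit{rare} otherwise. For common $a$, divide the frequencies by $\wh p_a$ to obtain $\wh\mu_a$. Define $\|\cdot\|_*$ by Equation \ref{eq:norm}, with $\mathcal A$ the set of common values.
\item Scan the common values in any order. Assign each to the group of an existing center with which it is declared equivalent. If there is none, make it the center of a new group. If more than $B-1$ centers arise, stop and return the uniform distribution.
\item Put all rare values in one further group. Let $g_t(a)$ be the group of $a$.
\item Set $\wh q_t(y\mid s)=\wh p_{(s,y)}/\sum_{y'}\wh p_{(s,y')}$, using the uniform distribution if the denominator is zero.
\end{enumerate}
The output is
\[
Q(y)=\prod_{t=1}^n\wh q_t(y_t\mid s_{t-1}),\qquad s_t=g_t(s_{t-1},y_t).
\]
One can sample from $Q$, or evaluate it exactly, in a single pass over the items.

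\begin{result}\label{r:learn} (Learning with a linear exponent). Suppose Assumption \ref{a:mix} holds.
\begin{enumerate}[(i)]
\item If every frequency in Step 1 is within $\tau$ of the corresponding probability, then $Q$ is within total variation distance $\eps$ of $D$.
\item For $\alpha\in(0,1)$, batches of size $\lceil\tau^{-2}\log(2nbB\Lambda/\alpha)\rceil$ ensure this with probability at least $1-\alpha$. The total sample size and running time are at most
\[
(nb/\eps)^{O(k)}\{1+\log(1/\alpha)\}^{O(1)},
\]
where the implied constants are absolute.
\end{enumerate}
\end{result}

Errors do not compound across steps, because every first-stage regression is fitted directly to observations from $D$. An imperfect summary $S_{t-1}$ is still a function of the earlier items, so Equation \ref{eq:stratum} holds exactly for the strata that it defines. The losses from pooling then simply add.

\section{Lower bounds for statistical query algorithms}
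\label{s:lower}

A statistical query algorithm \citep{kearns98} chooses functions $\phi$ with $|\phi|\le1$, possibly adaptively. For each, it receives a number within a tolerance $\tau$ of $\E_D[\phi(Y)]$. If it makes $R$ queries, we call $R/\tau^2$ its \textit{cost}. By Result \ref{r:learn}(i), our procedure can be run in this model, with answers truncated to $[0,1]$, at cost $(nb/\eps)^{O(k)}$.

In this section, items take values in $\{-1,1\}$. A \textit{noisy parity} on a set $J$ of items is the distribution
\[
D_{J,\eta}(y)=2^{-n}\Big(1+\eta\prod_{j\in J}y_j\Big),\qquad 0<\eta\le1.
\]
Every marginal that omits an item of $J$ is uniform, which makes $J$ hard to find. The question is how many classes are needed to produce such a distribution.

\begin{result}\label{r:parity} (Parities as mixtures).
\begin{enumerate}[(i)]
\item For every integer $m\ge1$ there is $\eta_m>0$ such that, for all $n$ and all $J$ with $|J|=m^2$, the distribution $D_{J,\eta_m}$ is a latent class model with at most $2m^3+2m^2+1$ classes.
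\item For every nonempty $J$, the distribution $D_{J,1}$ is a $(|J|+1)$-term signed mixture.
\end{enumerate}
\end{result}

The difficulty in part (i) is positivity. If two items have the same nonconstant mean as a function of the class, they are positively correlated, and so they reveal themselves. We index the classes by real numbers and take the item means to be rational functions. These functions share one pole, which produces the top interaction. Their other poles are real and simple, and the resulting sign changes allow lower interactions to cancel. The remaining obstruction consists of nonnegative functions with only the shared pole. We remove it by making the means factor through a plane curve with $m^2$ self-intersections, and such a curve can have degree $O(m)$.

\begin{result}\label{r:lower} (Lower bounds). Consider either of the following settings.
\begin{enumerate}[(i)]
\item The target is a latent class model with at most $k\ge5$ classes. Let $m$ be the largest integer with $2m^3+2m^2+1\le k$, put $\ell=m^2$, and let $\eps<\eta_m/4$.
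\item The target satisfies Assumption \ref{a:mix} with $k\ge2$. Put $\ell=k-1$, and let $\eps<1/4$.
\end{enumerate}
Let $n\ge\ell$. Suppose a possibly randomized statistical query algorithm attains total variation error at most $\eps$ with probability at least $2/3$, for every target and every valid way of answering its queries. Then its cost is at least
\[
\frac23\binom n\ell-1.
\]
\end{result}

In setting (i), $\ell=\{1+o(1)\}(k/2)^{2/3}$. Hence no statistical query algorithm learns latent class models at cost $f(k,\eps)\,n^{o(k^{2/3})}$, for any function $f$. In particular, the exponent $\sqrt k$ is not attainable.

In setting (ii), the upper and lower bounds match. For fixed $\eps<1/4$ and $n\ge k^2$, we have $\binom n{k-1}\ge n^{(k-1)/2}$, so the optimal cost is $n^{\Theta(k)}$. Any statistical query algorithm with a sublinear exponent for latent class models must therefore use the nonnegativity of the weights.

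The passage from parities to query lower bounds is standard \citep{kearns98,blum}, and \citet{cm} use moment matching in the same way. The improvement comes from the construction in Result \ref{r:parity}(i).

\section{Application to continuous items}
\label{s:app}

The exponent in Result \ref{r:learn} does not depend on the number of levels. We can therefore discretize finely and treat nonparametric latent class models of the kind studied by \citet{hall}, again without identifying the classes.

\begin{result}\label{r:cont} Suppose $D$ is a mixture, with nonnegative weights, of $k$ product distributions on $[0,1]^n$. Suppose that each univariate factor has an $L$-Lipschitz density, for a known $L$. Then, with probability at least $0.99$, $D$ can be learned to total variation error $\eps$ with sample size and running time $\{2n(1+L)/\eps\}^{O(k)}$.
\end{result}

\section{Discussion}
\label{s:disc}

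We have shown that mixtures of $k$ product distributions can be learned with an exponent linear in $k$, without separation, rank or minimum weight conditions. For signed weights, this determines the order of the optimal statistical query exponent. For latent class models, it narrows the possible range from $[\sqrt k,\,k^2]$ to $[k^{2/3},\,k]$, up to constant factors.

Some questions are left open. First, we have not closed this last gap. A natural next step is to determine the smallest number of classes that can produce a noisy parity of $\ell$ items, which Result \ref{r:parity} bounds by $O(\ell^{3/2})$.

Second, our estimate can be sampled and evaluated, but it is not itself a $k$-class model, whereas the estimate of \citet{fos} is. We do not know whether a $k$-class estimate can be found in the same time, or whether the dependence on $1/\eps$ can be reduced to a fixed polynomial.

Finally, the lower bounds apply to statistical query algorithms only. In Result \ref{r:lower}(i), the accuracy threshold depends only on $k$, but our proof gives no numerical value for it, unlike that of \citet{cm}. The bound concerns the exponent of $n$ for fixed $k$ and sufficiently small $\eps$.

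\appendix
\section{Proof of main results}
\label{app:proofs}

\subsection{Proof of Result \ref{r:relevance}}

We use induction on $k$. Let $\rho$ be the maximum of $|\nu(Y_J=z)|$ over $|J|\le k-1$ and all $z$, so that $\rho=\|\mu(\nu)\|_\infty$. The empty set gives $|\sum_uw_u|\le\rho$. If $k=1$, or if there are no items, then $\|\nu\|_1=|\sum_uw_u|$ and the claim holds.

Let $k\ge2$. Replacing the factors one at a time gives
\[
P_u=P_k+\sum_jP_{k,<j}\otimes(P_{uj}-P_{kj})\otimes P_{u,>j}.
\]
Multiply by $w_u$ and sum over $u$. Writing $e_y$ for the point mass at level $y$, we obtain
\begin{equation}\label{eq:telescope}
\nu=\Big(\sum_uw_u\Big)P_k+\sum_j\sum_yP_{k,<j}\otimes e_y\otimes\nu^{j,y},
\end{equation}
where
\[
\nu^{j,y}=\sum_{u=1}^kw_u\{P_{uj}(y)-P_{kj}(y)\}P_{u,>j}.
\]
The term $u=k$ vanishes, so $\nu^{j,y}$ is a $(k-1)$-term signed mixture on the items after $j$. For any set $J$ of at most $k-2$ such items, the product structure gives
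\[
\nu^{j,y}(Y_J=z)=\nu(Y_j=y,\,Y_J=z)-P_{kj}(y)\,\nu(Y_J=z).
\]
This is at most $2\rho$ in absolute value. By induction, $\|\nu^{j,y}\|_1\le2\rho(3nb)^{k-2}$. There are at most $nb$ pairs $(j,y)$, so Equation \ref{eq:telescope} yields
\[
\|\nu\|_1\le\rho+2nb(3nb)^{k-2}\rho\le(3nb)^{k-1}\rho.\tag*{$\square$}
\]

\subsection{Proof of Result \ref{r:equiv}}

The minimum in Equation \ref{eq:norm} is attained, because the objective is continuous and at least $\|c\|_1$. The function $\|\cdot\|_*$ is absolutely homogeneous and subadditive, and it vanishes only at zero. It is therefore a norm.

Write $\mu_a=\mu(\nu_a)$. Taking $c=0$ shows that $\|x\|_*\le\Lambda\|x\|_\infty$, and taking $c$ to be a coordinate vector shows that $\|\wh\mu_a\|_*\le1$. Hence
\begin{equation}\label{eq:close}
\|\wh\mu_a-\mu_a\|_*\le\delta/4,\qquad\|\mu_a\|_*\le1+\delta/4.
\end{equation}

For (i), let $V$ be the span of the $k$ product distributions, and let $\nu\in V$. For any $c$, the measure $\nu-\sum_ac_a\nu_a$ belongs to $V$. Since $\|\nu_a\|_1=1$, Result \ref{r:relevance} gives
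\begin{align*}
\|\nu\|_1&\le\|c\|_1+\Lambda\Big\|\mu(\nu)-\sum_ac_a\mu_a\Big\|_\infty\\
&\le(1+\delta/4)\|c\|_1+\Lambda\Big\|\mu(\nu)-\sum_ac_a\wh\mu_a\Big\|_\infty .
\end{align*}
Minimizing over $c$ shows that $\|\nu\|_1\le(5/4)\|\mu(\nu)\|_*$. If $a$ and $a'$ are declared equivalent, then $\|\mu_a-\mu_{a'}\|_*\le3\delta/2$ by Equation \ref{eq:close}. Thus $\|\nu_a-\nu_{a'}\|_1\le15\delta/8\le2\delta$.

For (ii), the vectors $\mu_a$ lie in the space $\mu(V)$, which has dimension at most $k$. If $a$ and $a'$ are not declared equivalent, then $\|\mu_a-\mu_{a'}\|_*>\delta/2$ by Equation \ref{eq:close}. Within $\mu(V)$, the balls of radius $\delta/4$ around the points of the subset are therefore disjoint. They all lie in the ball of radius $1+\delta/2$ around zero. Comparing volumes, their number is at most $(4/\delta+2)^k\le(6/\delta)^k$. \hfill$\square$

\subsection{Proof of Result \ref{r:learn}}

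Suppose all frequencies are accurate to within $\tau$. Below, the maps $g_t$ are held fixed, and probabilities refer to a new observation from $D$.

\paragraph{One step of pooling.} Fix $t$ and put $p_a=D(C_t=a)$. A common value has $p_a\ge\gamma-\tau>0$. Let $x=D(C_t=a,\,Y_J=z)\le p_a$, and let $\wh x$ be its estimate. Then
\[
\Big|\frac{\wh x}{\wh p_a}-\frac x{p_a}\Big|
\le\frac{|\wh x-x|}{\wh p_a}+\frac x{p_a}\frac{|p_a-\wh p_a|}{\wh p_a}
\le\frac{2\tau}\gamma=\frac\delta{4\Lambda}.
\]
Together with Equation \ref{eq:stratum}, this verifies the conditions of Result \ref{r:equiv} for the common values. No two centers are equivalent, so there are at most $B-1$ centers. The procedure therefore does not stop, and $S_t$ takes at most $B$ values.

Let $\bar\nu_s$ denote the distribution of $(Y_{t+1},\dots,Y_n)$ given $S_t=s$. For a common value $a$, the distribution $\nu_a$ is within $2\delta$ of that of its center in $\|\cdot\|_1$. It is therefore within $4\delta$ of that of every member of its group. Since $\bar\nu_{g_t(a)}$ is a convex combination of these distributions, $\|\nu_a-\bar\nu_{g_t(a)}\|_1\le4\delta$.

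There are at most $bB$ rare values, each with probability at most $\gamma+\tau\le2\gamma$. Their total probability is at most $2\delta$, and each contributes a distance of at most $2$. Hence
\begin{equation}\label{eq:loss}
\sum_{a:\,p_a>0}p_a\|\nu_a-\bar\nu_{g_t(a)}\|_1\le8\delta.
\end{equation}

\paragraph{Accumulation over items.} Let $q_t(y\mid s)=D(Y_t=y\mid S_{t-1}=s)$, defined arbitrarily for null states. Let $Q^*$ be defined like $Q$, with $q_t$ in place of $\wh q_t$. By induction on $t$, the pair $C_t=(S_{t-1},Y_t)$ has the same distribution under $Q^*$ as under $D$.

Define $G_t$ by drawing the first $t$ items from $Q^*$, and then drawing the remaining items from their conditional distribution under $D$ given the realized value of $S_t$. Thus $G_0=D$ and $G_n=Q^*$.

Under both $G_{t-1}$ and $G_t$, the first $t$ items are distributed as under $Q^*$. Given these items, the remaining ones have distribution $\nu_{C_t}$ under $G_{t-1}$ and $\bar\nu_{S_t}$ under $G_t$. It follows that $\|G_{t-1}-G_t\|_1$ equals the left side of Equation \ref{eq:loss}. Summing over $t$ gives
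\[
\|D-Q^*\|_1\le8n\delta.
\]

\paragraph{Estimated transitions.} Put $p_s=\sum_yp_{(s,y)}$ and $\wh p_s=\sum_y\wh p_{(s,y)}$. Since $\wh p_s\wh q_t(y\mid s)=\wh p_{(s,y)}$, we have
\[
p_s\|\wh q_t(\cdot\mid s)-q_t(\cdot\mid s)\|_1
\le|p_s-\wh p_s|+\sum_y|\wh p_{(s,y)}-p_{(s,y)}|\le2b\tau.
\]
Replace $q_t$ by $\wh q_t$ one step at a time, starting from $t=n$. When step $t$ is replaced, $S_{t-1}$ still has its distribution under $D$. The change in $\|\cdot\|_1$ is therefore at most $2bB\tau\le2\delta$.

Thus $\|Q^*-Q\|_1\le2n\delta$, and $\|D-Q\|_1\le10n\delta=2\eps$. This proves (i).

\paragraph{Sample size and running time.} Each step estimates at most $bB\Lambda$ probabilities. Conditionally on the earlier batches, the corresponding events are fixed. With batch size $M$, Hoeffding's inequality bounds the probability of any error larger than $\tau$ by $2nbB\Lambda\exp(-2M\tau^2)$. For the stated $M$, this is at most $\alpha$.

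Each of $B$, $\Lambda$ and $1/\tau$ is at most $(nb/\eps)^{O(k)}$. Apart from tabulating frequencies, each step solves at most $(bB)^2$ linear programs, each with $O(bB+\Lambda)$ variables and constraints. Their coefficients are rational, with $O(\log(M\Lambda))$ bits. Linear programs can be solved in polynomial time, which proves (ii). \hfill$\square$

\subsection{Proof of Result \ref{r:parity}}

Items outside $J$ are given mean zero in every component. It therefore suffices to treat $J=\{1,\dots,\ell\}$. A measure on $\{-1,1\}^\ell$ is determined by the integrals of $\prod_{j\in I}y_j$ over subsets $I\subseteq J$.

For (ii), choose distinct $x_0,\dots,x_\ell\in[-1,1]$, and let every item in component $u$ have mean $x_u$. The Vandermonde system
\[
\sum_{u=0}^\ell w_ux_u^s=1\{s=0\}+1\{s=\ell\},\qquad s=0,\dots,\ell,
\]
has a solution, and this gives the required weights.

For (i), put $\ell=m^2$ and $d=2m+1$. Let $T_d$ denote the Chebyshev polynomial, so that $T_d(\cos\theta)=\cos d\theta$.

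\paragraph{Self-intersections.} For $1\le i,h\le m$, define
\[
z^\pm_{ih}=\cos\Big\{\pi\Big(\frac id\pm\frac h{d+1}\Big)\Big\}.
\]
Then
\begin{equation}\label{eq:nodes}
T_d(z^\pm_{ih})=(-1)^i\cos\frac{\pi hd}{d+1},\qquad
T_{d+1}(z^\pm_{ih})=(-1)^h\cos\frac{\pi i(d+1)}d.
\end{equation}
Neither value depends on the sign.

The $2\ell$ numbers $z^\pm_{ih}$ are distinct. Indeed, all the angles lie in $(-\pi,\pi)$, so a coincidence would require
\[
i(d+1)+\sigma hd=\pm\{i'(d+1)+\sigma'h'd\}
\]
for signs $\sigma,\sigma'$. Reducing modulo $d$ gives $i\equiv\pm i'$. Since $2\le i+i'<d$, the outer sign is positive and $i=i'$. It follows that $\sigma h=\sigma'h'$.

\paragraph{Choice of the shared pole.} The $\ell$ rational functions
\[
x\mapsto\frac1{z^+_{ih}-x}-\frac1{z^-_{ih}-x}
\]
have disjoint sets of poles, so they are linearly independent. Their Wronskian is therefore a nonzero rational function. Computing the derivatives shows that, for all but finitely many $\xi$, the $\ell\times\ell$ matrix
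\begin{equation}\label{eq:wronskian}
\Big[(z^+_{ih}-\xi)^{-s}-(z^-_{ih}-\xi)^{-s}\Big]_{(i,h),\ 1\le s\le\ell}
\end{equation}
is defined and nonsingular. This is the classical argument that a curve has only finitely many Weierstrass points. Fix such a point $\xi=\cos\theta_0$ with $\theta_0/\pi$ irrational, and set
\[
F(x)=T_{d+1}(x)-T_{d+1}(\xi),\qquad H(x)=T_d(x)-T_d(\xi).
\]

Since $|T_{d+1}(\xi)|<1$, the polynomial $F$ has $d+1$ simple roots, all in $(-1,1)$. By Equation \ref{eq:nodes} and irrationality, none of them is a point $z^\pm_{ih}$.

Moreover, $\xi$ is the only common root of $F$ and $H$. To see this, write a common root as $\cos\theta$. Modulo $2\pi$,
\[
(d+1)\theta\equiv\sigma(d+1)\theta_0,\qquad d\theta\equiv\sigma'd\theta_0
\]
for signs $\sigma,\sigma'$. If the signs agree, subtraction gives $\theta\equiv\sigma\theta_0$, so the root is $\xi$. If they differ, eliminating $\theta$ gives $2d(d+1)\theta_0\equiv0$, contrary to irrationality.

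\paragraph{The item means.} Choose distinct real numbers $\lambda_1,\dots,\lambda_\ell$ so small that each $F+\lambda_jH$ has $d+1$ simple real roots, none of which is a point $z^\pm_{ih}$. All these polynomials vanish at $\xi$. No two have another root in common, since it would be a common root of $F$ and $H$. Define
\[
r_j=\frac1{F+\lambda_jH},\qquad r_I=\prod_{j\in I}r_j,\qquad
\mathcal L=\operatorname{span}\{r_I:\emptyset\ne I\subseteq J\}.
\]
Each $r_I$ with $I\ne\emptyset$ vanishes at infinity and has a pole of order exactly $|I|$ at $\xi$. Its other poles are simple and belong to a fixed set of $d\ell$ real points. Partial fractions give
\[
\dim\mathcal L\le\ell+d\ell=2m^3+2m^2.
\]
By Equation \ref{eq:nodes}, every $\phi\in\mathcal L$ also satisfies $\phi(z^+_{ih})=\phi(z^-_{ih})$ for all $i,h$.

Let $\mathcal X$ be the real line with all these poles removed. We claim that the only $\phi\in\mathcal L$ that is nonnegative on $\mathcal X$ is zero. A rational function changes sign at a simple real pole, so such a $\phi$ has no pole other than $\xi$. Since it vanishes at infinity,
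\[
\phi(x)=\sum_{s=1}^\ell c_s(x-\xi)^{-s}.
\]
The equalities $\phi(z^+_{ih})=\phi(z^-_{ih})$ say that the nonsingular matrix in Equation \ref{eq:wronskian} annihilates $c$. Hence $\phi=0$.

\paragraph{The class weights.} Evaluation at $x\in\mathcal X$ is an element of the dual space $\mathcal L^*$. Let $K$ be the convex hull of these evaluations. The origin is an interior point of $K$. Otherwise, a separating or supporting hyperplane would give a nonzero $\phi\in\mathcal L$ that is nonnegative on $\mathcal X$.

Let $\psi\in\mathcal L^*$ extract the coefficient of $(x-\xi)^{-\ell}$ in the Laurent expansion at $\xi$. Then $\psi(r_J)\ne0$, while $\psi(r_I)=0$ for every nonempty $I\ne J$. Choose a small $\kappa$ such that $\kappa\psi\in K$ and $\kappa\psi(r_J)>0$. By Carath\'eodory's theorem, there are at most $\dim\mathcal L+1$ points $x_u\in\mathcal X$, with nonnegative weights $w_u$ summing to one, such that
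\[
\sum_uw_ur_I(x_u)=\kappa\psi(r_I)\qquad\text{for all }\emptyset\ne I\subseteq J.
\]
Choose $\beta>0$ with $\beta|r_j(x_u)|\le1$ for all $u$ and $j$. In class $u$, let the items be independent, with item $j$ having mean $\beta r_j(x_u)$. The mixture satisfies
\[
\E\Big[\prod_{j\in I}Y_j\Big]=\beta^{|I|}\kappa\psi(r_I)\qquad\text{for all }\emptyset\ne I\subseteq J.
\]
It is therefore $D_{J,\eta_m}$, with $\eta_m=\beta^\ell\kappa\psi(r_J)>0$. \hfill$\square$

\subsection{Proof of Result \ref{r:lower}}

Take $\eta=\eta_m$ in setting (i) and $\eta=1$ in setting (ii). By Result \ref{r:parity}, each of the $\binom n\ell$ distributions $D_{J,\eta}$ with $|J|=\ell$ is a permitted target. Any two of them are at total variation distance $\eta/2>2\eps$. A given output is therefore accurate for at most one of them.

Let $\E_0$ denote expectation under the uniform distribution. For a query $\phi$,
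\[
\E_{D_{J,\eta}}[\phi]-\E_0[\phi]=\eta\,\E_0\Big[\phi(Y)\prod_{j\in J}Y_j\Big].
\]
By Parseval's identity, this exceeds $\tau$ in absolute value for at most $\tau^{-2}$ sets $J$. For target $D_{J,\eta}$, answer each query with $\E_0[\phi]$ whenever that answer is valid, and with the true expectation otherwise.

Fix the internal randomness of the algorithm, and consider the run in which every answer is $\E_0[\phi]$. For all but at most $R/\tau^2$ sets $J$, the actual run coincides with this one. Its output is accurate for at most one $J$. Averaging over the internal randomness and a uniformly chosen $J$ gives
\[
\frac23\le\frac{R/\tau^2+1}{\binom n\ell},
\]
which is the stated bound. \hfill$\square$

\subsection{Proof of Result \ref{r:cont}}

Divide $[0,1]$ into $b=\max\{2,\lceil nL/\eps\rceil\}$ equal intervals. Averaging an $L$-Lipschitz density over each interval changes it by at most $L/b$ in $L^1$. Averaging all the factors therefore changes each product distribution, and hence $D$, by at most $nL/b\le\eps$ in $L^1$. This is at most $\eps/2$ in total variation.

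The discretized observations follow a latent class model with $b$ levels. Apply Result \ref{r:learn} with error $\eps/2$ and $\alpha=0.01$, and spread the estimated mass uniformly within each cell. The total error is at most $\eps$, and substituting the value of $b$ gives the stated cost. \hfill$\square$

\end{document}
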